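\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{convention}[equation]{Convention}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\etp}{etp}

\title{The Coxeter types of chamber-transitive buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Tits, the diagram of a thick building has no subdiagram of type $H_3$. We show that this remains the only restriction if the building is required to have a chamber-transitive automorphism group. The proof equips the panels of a building with coordinates in $\SU(2)$, modelled on the flag manifolds of compact Lie groups, and shows that such buildings can be amalgamated at arbitrary chambers.
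\end{abstract}

\section{Introduction}

In \cite{T77}, Tits determined the finite Coxeter groups which occur as Weyl groups. He proved that there are no thick buildings of type $H_3$ or $H_4$, and he used a free construction to obtain generalised $m$-gons with a strongly transitive automorphism group for every $m$. Since residues of thick buildings are thick, the first result excludes every Coxeter diagram with a subdiagram of type $H_3$. In the other direction, Ronan and Tits \cite{RT} showed that buildings can be grown outwards from a base chamber, with obstructions only in the spherical residues of rank~3. Their method singles out the base chamber, and in general it provides no automorphism which moves this chamber. This leaves the problem of deciding which Coxeter diagrams admit a thick building with a chamber-transitive group.

Examples are known for several classes of diagrams. Kac--Moody groups \cite{T87} cover all diagrams with labels in $\{2,3,4,6,\infty\}$, and their twisted forms \cite{Hee} cover certain diagrams with label~$8$. In rank~2, there are the polygons of Tits and those of Tent \cite{Tent}. Many two-dimensional examples come from polygons of groups, see for instance \cite{GP}. Free constructions for diagrams without a subdiagram of type $A_3$ are studied in \cite{Str}.

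The difficulty lies in the mixed diagrams, such as the path with labels $5,4,3,3,4,5$. A residue of type $A_3$ or $B_3$ is Moufang and thus imposes an algebraic structure on its panels. The same panels may lie in generalised pentagons, which are never Moufang. A chamber-transitive group has to respect both kinds of residues.

In this paper, we solve the problem for all diagrams. We show in~\ref{thm:main} that \emph{a Coxeter system is the type of a thick building with a chamber-transitive automorphism group if and only if its diagram has no subdiagram of type $H_3$}. Moreover, the building can be partitioned into apartments which are permuted by the group. We do not prove that the action can be made strongly transitive, so our result does not determine the Weyl groups of BN-pairs.

Our main tool is the notion of a \emph{framing}. It assigns an element of $\SU(2)$ to each pair of adjacent chambers, subject to the relations of a compact Lie group on the crystallographic residues of rank~2. The model for this is the presentation of compact Lie groups and of unitary forms of Kac--Moody groups by their subgroups of rank at most~2, due to Borovoi \cite{Bor} and Kac--Peterson \cite{KP}. A framing does not refer to a base chamber, but it is rigid enough to support an outward construction in the manner of \cite{RT} from any chamber. We use this to amalgamate countable parts of two framed buildings at prescribed chambers. To keep the two parts apart, we rotate one of them by phases read off from a real reflection representation, a step which does not need a root lattice. The automorphisms are then obtained by a standard argument with existentially universal structures.

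Section~\ref{sec:prelim} contains the facts on Coxeter groups, polygons and compact groups that we need. Framings are introduced in Section~\ref{sec:framed} and normalised along an apartment in Section~\ref{sec:normal}. In Section~\ref{sec:towers}, we describe a framed building as seen from one of its chambers. This description is used in Section~\ref{sec:amalg} to prove the amalgamation theorem (Theorem~\ref{thm:amalg}), from which we deduce the main result (Theorem~\ref{thm:main}) in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prelim}

\begin{notation}\label{not:cox}
Until~\ref{thm:main}, we fix a Coxeter system $(W,S)$ of finite rank whose diagram has no subdiagram of type $H_3$. We denote its length function by $\ell$ and the order of $st$ by $m_{st}$. We write $v\le w$ if $\ell(w)=\ell(v)+\ell(v^{-1}w)$, and we put $D(w):=\{s\in S\mid ws<w\}$.

Let $J\subseteq S$ and $W_J:=\langle J\rangle$. An element $u\in W$ is \emph{$J$-reduced} if $D(u)\cap J=\emptyset$, that is, if it is the shortest element of $uW_J$. The set $J$ is \emph{spherical} if $W_J$ is finite, and then $w_J$ denotes the longest element of $W_J$. It is \emph{reducible} if it is the disjoint union of two non-empty sets which commute elementwise.
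\end{notation}

\begin{rem}\label{rem:meet}
The set $D(w)$ is spherical, and $ww_J$ is $J$-reduced for all $J\subseteq D(w)$. If $s,t\in D(w)$ and $v\le ws$, $v\le wt$, then $s,t\in D(v^{-1}w)$ and hence $v\le ww_{\{s,t\}}$.
\end{rem}

\begin{definition}
A pair $\{s,t\}$ of distinct elements of $S$ is \emph{ordinary} if $m_{st}\in\{2,3,4,6\}$, and \emph{exceptional} otherwise. A subset of $S$ is \emph{ordinary} if it contains no exceptional pair. We denote by $N(s)$ the set consisting of $s$ and all $t$ for which $\{s,t\}$ is an ordinary pair.
\end{definition}

\begin{rem}\label{rem:cases}
Since the diagram contains no $H_3$, the classification of finite Coxeter groups shows that every non-empty spherical subset of $S$ is reducible, or irreducible and ordinary, or an exceptional pair.
\end{rem}

\begin{lemma}\label{lem:descent}
If $D(w)=\{s,t\}$ is an exceptional pair, then $D(ws)\subseteq\{t\}$.
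\end{lemma}
\begin{proof}
We use the geometric representation, with basis $(e_r)_{r\in S}$ and form $(e_r,e_q)=-\cos(\pi/m_{rq})$. Call a vector \emph{positive} if all its coefficients are non-negative. For $r\in S\setminus\{s,t\}$, we have to show that $ws(e_r)$ is positive. If $r$ commutes with $s$ and $t$, then $ws(e_r)=w(e_r)$ is positive because $r\notin D(w)$.

Otherwise $W_{\{r,s,t\}}$ is infinite by~\ref{rem:cases}. Choose $p=p_se_s+p_te_t$ such that $y:=e_r+p$ is orthogonal to $e_s$ and $e_t$, and put $\gamma:=\cos(\pi/m_{st})$. Then $p_s-\gamma p_t=(p,e_s)\ge0$ and $p_t-\gamma p_s=(p,e_t)\ge0$, so $p_s,p_t\ge0$. The form is not positive definite on the span of $e_r,e_s,e_t$, so $(y,e_r)=(y,y)\le0$. Thus $y$ is positive and $(y,e_q)\le0$ for all $q\in S$. By induction on $\ell(u)$, using $uq(y)=u(y)-2(y,e_q)u(e_q)$, the vector $u(y)$ is positive for all $u\in W$.

Further, $s(p)=(2\gamma p_t-p_s)e_s+p_te_t$ is positive because $2\gamma^2\ge1$. Hence $p':=-w_{\{s,t\}}s(p)$ is a non-negative combination of $e_s$ and $e_t$. Write $w=uw_{\{s,t\}}$. As $u$ is $\{s,t\}$-reduced, $u(p')$ is positive. Therefore $ws(e_r)=u(y)+u(p')$ is positive.
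\end{proof}

\begin{convention}
A building is a set of chambers with a Weyl distance $\delta$, as in \cite[Chapter~5]{AB}. Automorphisms and isometries preserve $\delta$. Consecutive chambers of a gallery are distinct. A generalised $m$-gon is also viewed as a bipartite graph of diameter $m$ and girth $2m$, whose edges are the chambers and whose vertices are the panels.
\end{convention}

We will recognise buildings by the following criterion of Tits.

\begin{prop}[{\cite{T81}, \cite[Chapter~4]{Ron}}]\label{prop:crit}
Let $X$ be a connected chamber system over $S$ in which every residue of type $\{s,t\}$ is a generalised $m_{st}$-gon (a tree without leaves if $m_{st}=\infty$). Assume that there is a chamber $c$ such that any two galleries of reduced type from $c$ to a common chamber have types which represent the same element of $W$. Then $X$ is a building of type $(W,S)$.
\end{prop}

The next two lemmas will take care of the exceptional pairs. The second one is a variant of the free completion in \cite{T77}.

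\begin{lemma}\label{lem:glue}
Let $\Gamma_1$, $\Gamma_2$ be graphs of girth at least $2m$ whose intersection is a $2m$-cycle $Z$. Then $\Gamma_1\cup\Gamma_2$ has girth at least $2m$.
\end{lemma}
\begin{proof}
By the girth assumption, $Z$ is isometrically embedded in both graphs, and hence in their union. Let $C$ be a cycle which lies in neither graph. Then $C$ contains a path $P$ in $\Gamma_1$ which meets $Z$ only in its two distinct ends. If these have distance $d$ in $Z$, then $P$ has length at least $2m-d$, and the rest of $C$ has length at least~$d$.
\end{proof}

\begin{lemma}\label{lem:complete}
Let $m\ge3$ and let $\Gamma_0$ be a countable connected bipartite graph of girth $2m$ whose edge set is partitioned into $2m$-cycles. Then $\Gamma_0$ is a subgraph of a generalised $m$-gon $\Gamma$ such that every vertex of $\Gamma$ has valency $2^{\aleph_0}$ and the partition extends to a partition of the edge set of $\Gamma$ into $2m$-cycles.
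\end{lemma}
\begin{proof}
Repeat the following three operations countably many times.
\begin{enumerate}[(i)]
\item Attach $2^{\aleph_0}$ new $2m$-cycles at each vertex.
\item Join any two vertices at distance $m+1$ by one new path of length $m-1$.
\item Complete each edge created in (ii) to a $2m$-cycle by a new path of length $2m-1$.
\end{enumerate}
The graph stays connected and bipartite, and the cycles from (i) and (iii) extend the partition. These two operations create no cycle of length less than $2m$. Consider a cycle which contains exactly $j\ge1$ of the paths from (ii). If $j=1$, its length is at least $(m-1)+(m+1)$. If $j=2$, its length is even and exceeds $2m-2$ because the two paths do not have the same ends. If $j\ge3$, its length is at least $3m-3\ge2m$.

Hence the union $\Gamma$ has girth $2m$. Two vertices at distance $m+1$ in $\Gamma$ would have this distance from some stage on, which (ii) makes impossible. Thus $\Gamma$ has diameter~$m$.
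\end{proof}

Finally, we introduce the compact groups.

\begin{notation}\label{not:su2}
Put $\T:=\{p\in\C\mid |p|=1\}$. We write elements of $\SU(2)$ as
\[
k=\begin{pmatrix}a&b\\-\bar b&\bar a\end{pmatrix},\qquad a=a(k),\quad b=b(k).
\]
For $p\in\T$, let $d(p)$ be the diagonal element with $a=p$, and let $\varphi_p$ be the automorphism of $\SU(2)$ which fixes $a$ and multiplies $b$ by $p$. For each $s\in S$, let $K_s$ be a copy of $\SU(2)$, let $T_s=\{d_s(p)\mid p\in\T\}$ be its diagonal subgroup and let $n_s\in K_s$ be the element with $a=0$ and $b=1$.

The \emph{coordinate} of $k\in K_s\setminus T_s$ is $z(k):=\bar a/b$. It induces a bijection from $(K_s/T_s)\setminus\{T_s\}$ to $\C$. For $k,k'\in K_s\setminus T_s$, we have
\begin{equation}\label{eq:antipode}
a(k)=0\iff z(k)=0,\qquad a(k^{-1}k')=0\iff z(k)\overline{z(k')}=-1.
\end{equation}
\end{notation}

\begin{notation}\label{not:cartan}
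We fix integers $(a_{st})_{s,t\in S}$ as follows. We put $a_{ss}:=2$. If $m_{st}\in\{3,4,6\}$, then $a_{st}$ and $a_{ts}$ are negative with product $4\cos^2(\pi/m_{st})$. In all other cases, $a_{st}:=0$.

If $J\subseteq S$ is ordinary and spherical, then $(a_{st})_{s,t\in J}$ is a Cartan matrix of finite type. We denote by $K_J$ the standard compact form of the corresponding simply connected complex Chevalley group. It is generated by the groups $K_s$ for $s\in J$.
\end{notation}

\begin{rem}\label{rem:compact}
We will use the following standard properties of $K_J$, see \cite{Ste}.
\begin{enumerate}[(i)]
\item For $I\subseteq J$, the groups $K_s$ with $s\in I$ generate a copy of $K_I$. If $m_{st}=2$, then $K_{\{s,t\}}=K_s\times K_t$.
\item The groups $T_s$ generate their direct product $T_J$, and $K_I\cap T_J=T_I$.
\item We have $d_t(p)kd_t(p)^{-1}=\varphi_{p^{a_{ts}}}(k)$ for $k\in K_s$. For every $(p_s)\in\T^J$, some automorphism of $K_J$ induces $\varphi_{p_s}$ on each $K_s$.
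\item The elements $n_s$ normalise $T_J$ and satisfy the braid relations.
\item The set $\Delta_J:=K_J/T_J$ is a building of type $(W_J,J)$. The $s$-panel of $gT_J$ is $gK_sT_J/T_J$, which is in bijection with $K_s/T_s$.
\end{enumerate}
The last assertion is a consequence of the Iwasawa decomposition.
\end{rem}

\section{Framed buildings}\label{sec:framed}

\begin{definition}\label{def:framing}
Let $\Delta$ be a building of type $(W,S)$. A \emph{framing} of $\Delta$ assigns a \emph{label} $k(x,y)\in K_s$ to any two chambers $x,y$ in a common $s$-panel, such that the following conditions hold.
\begin{enumerate}[(F1)]
\item If $x,x',x''$ lie in an $s$-panel $P$, then $k(x,x')k(x',x'')=k(x,x'')$, and $y\mapsto k(x,y)T_s$ is a bijection from $P$ to $K_s/T_s$.
\item If $J$ is an ordinary pair, then the product of the labels along any closed gallery in a $J$-residue is trivial in $K_J$.
\end{enumerate}
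By (F1), the $s$-panel of $x$ contains a unique chamber $y$ with $a(k(x,y))=0$. We call it the \emph{$s$-antipode} of $x$ and denote it by $xs$. Note that $(xs)s=x$. The last condition is:
\begin{enumerate}[(F1),start=3]
\item If $\{s,t\}$ is exceptional and $m_{st}<\infty$, then $x(st)^{m_{st}}=x$ for all $x\in\Delta$.
\end{enumerate}
A \emph{framed building} is a building together with a framing. It is thick by (F1).
\end{definition}

\begin{lemma}\label{lem:action}
In a framed building, the antipode maps define a right action of $W$ on the set of chambers, and $\delta(x,xw)=w$ for all $x\in\Delta$ and $w\in W$. In particular, each orbit $xW$ is an apartment.
\end{lemma}
\begin{proof}
Let $J=\{s,t\}$ be ordinary. By (F2), multiplying the labels along galleries from $x$ defines a map from the $J$-residue of $x$ to $\Delta_J$. It is bijective on panels, so it preserves galleries of reduced type and is therefore injective. Each label $k(y,ys)$ lies in $n_sT_s$, and likewise for $t$. By~\ref{rem:compact}~(iv), the chambers $x$ and $x(st)^{m_{st}}$ have the same image, so they are equal. Together with (F3), this yields the action. A reduced expression of $w$ gives a gallery of that type from $x$ to $xw$.
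\end{proof}

This action is not by automorphisms of $\Delta$. The next lemma describes the modifications of a framing that we will use.

\begin{lemma}\label{lem:gauge}
Let $k$ be a framing of $\Delta$. For each $s\in S$, let $\lambda_s,\kappa_s\colon\Delta\to\T$ be functions such that $\lambda_s$ is constant on residues of type $S\setminus\{s\}$ and $\kappa_s$ is constant on residues of type $N(s)$. Put $\rho_s:=\kappa_s\prod_{t\ne s}\lambda_t^{-a_{ts}}$ and, for $x,y$ in a common $s$-panel,
\[
k'(x,y):=d_s(\lambda_s(x))^{-1}\,\varphi_{\rho_s(x)}\bigl(k(x,y)\bigr)\,d_s(\lambda_s(y)).
\]
Then $k'$ is a framing with the same antipodes as $k$. For $x\neq y$, it satisfies
\begin{align}
b(k'(x,y))&=\rho_s(x)\lambda_s(x)^{-1}\lambda_s(y)^{-1}\,b(k(x,y)),\label{eq:b}\\
z(k'(x,y))&=\rho_s(x)^{-1}\lambda_s(x)^{2}\,z(k(x,y)).\label{eq:z}
\end{align}
\end{lemma}
\begin{proof}
Since $\rho_s$ is constant on $s$-panels, (F1) holds. A matrix multiplication gives~\eqref{eq:b} and $a(k'(x,y))=\lambda_s(x)^{-1}\lambda_s(y)a(k(x,y))$. This implies~\eqref{eq:z}, the assertion on antipodes and (F3).

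Let $R$ be a residue whose type $J=\{s,t\}$ is an ordinary pair. For $q\in J$, the function $p_q:=\kappa_q\prod_{r\notin J}\lambda_r^{-a_{rq}}$ is constant on $R$. Let $\psi$ be the automorphism of $K_J$ which induces $\varphi_{p_q}$ on $K_q$, and put $h(x):=d_s(\lambda_s(x))d_t(\lambda_t(x))$. By~\ref{rem:compact}~(iii), we have $k'(x,y)=h(x)^{-1}\psi(k(x,y))h(y)$ for all adjacent $x,y\in R$. Hence (F2) holds.
\end{proof}

\section{Normalising a framing}\label{sec:normal}

\begin{notation}
In this section, $\Delta$ is a framed building and $c$ is a chamber of $\Delta$. We identify the apartment $cW$ with $W$. Distinct cosets $wW_J$ lie in distinct $J$-residues. Hence we may specify functions $\lambda_s$, $\kappa_s$ as in~\ref{lem:gauge} by giving arbitrary values on the cosets of $W_{S\setminus\{s\}}$ and $W_{N(s)}$, respectively. On residues which do not meet $cW$, we use the value~$1$.
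\end{notation}

\begin{definition}
A framing $k$ is \emph{normalised at $c$} if $k(w,ws)=n_s$ whenever $w<ws$.
\end{definition}

\begin{prop}\label{prop:normal}
There is a framing with the same antipodes as the given one which is normalised at~$c$.
\end{prop}
\begin{proof}
We apply~\ref{lem:gauge}. By~\eqref{eq:b}, we need
\begin{equation}\label{eq:E}
b(k(w,ws))\,\kappa_s(w)\prod_{t\ne s}\lambda_t(w)^{-a_{ts}}=\lambda_s(w)\lambda_s(ws)
\end{equation}
for all $(w,s)$ with $w<ws$. Call $(w,s)$ \emph{free} if $D(ws)$ is $\{s\}$ or an exceptional pair. We first solve~\eqref{eq:E} for all free pairs.

At stage $j\ge0$, we choose, for all $s$, the values of $\lambda_s$ on the cosets whose shortest element has length $j$ and the values of $\kappa_s$ on the cosets whose shortest element has length $j-1$. Let $\ell(ws)=j$. All values in~\eqref{eq:E} have been chosen before stage $j$, with two possible exceptions. The value $\lambda_s(ws)$ is chosen at stage $j$ if $D(ws)=\{s\}$, and $\kappa_s(w)$ is chosen at stage $j$ if $w$ is $N(s)$-reduced. In either case, this value occurs in no other equation of stage~$j$. If $(w,s)$ is free, then one of the two cases applies by~\ref{lem:descent}. Thus we can satisfy~\eqref{eq:E} for all free pairs. Let $k'$ be the resulting framing.

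We show by induction on $\ell(ws)$ that $k'(w,ws)=n_s$ for the other pairs too. By~\ref{rem:cases}, there is $t\in D(ws)$ such that $J:=\{s,t\}$ is an ordinary pair. Consider the two minimal galleries from $wsw_J$ to $ws$. By induction, all their labels are $n_s$ or $n_t$, except possibly the last ones, which are $n_sd_s(p)$ and $n_td_t(q)$ for some $p,q\in\T$. By (F2) and the braid relation, $d_s(p)=d_t(q)$ in $K_J$. Hence $p=1$ by~\ref{rem:compact}~(ii).
\end{proof}

A normalised framing can still be rotated at every panel of the apartment.

\begin{prop}\label{prop:rotate}
Let $k$ be normalised at $c$ and let $E\subseteq\C$ be countable. Then there is a framing $k'$, normalised at $c$ and with the same antipodes, with the following property. Whenever $w<ws$, there exists $\theta\in\T\setminus E$ such that $z(k'(w,y))=\theta z(k(w,y))$ for all $y\ne w$ in the $s$-panel of $w$.
\end{prop}
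\begin{proof}
Put $\hat a_{st}:=-2\cos(\pi/m_{st})$ if $\{s,t\}$ is exceptional and $\hat a_{st}:=a_{st}$ otherwise. Let $V$ be a real vector space with basis $(\alpha_s,\omega_s)_{s\in S}$. Define linear forms $\alpha_s^\vee$ by $\alpha_s^\vee(\alpha_t):=\hat a_{st}$, $\alpha_s^\vee(\omega_s):=1$ and $\alpha_s^\vee(\omega_t):=0$ for $t\neq s$. Then $s(v):=v-\alpha_s^\vee(v)\alpha_s$ defines an action of $W$ on $V$. Indeed, if $s\ne t$ and $m_{st}<\infty$, then $V$ is the direct sum of $\ker\alpha_s^\vee\cap\ker\alpha_t^\vee$ and the plane spanned by $\alpha_s,\alpha_t$. On this plane, $s$ and $t$ act as in the geometric representation, up to rescaling the basis.

The vector $\omega_s$ is fixed by $S\setminus\{s\}$, and $\eta_s:=\sum_{t\in S}a_{ts}\omega_t-\alpha_s$ is fixed by $N(s)$. For any real linear form $f$ on $V$, we may therefore apply~\ref{lem:gauge} with
\[
\lambda_s(w):=e^{if(w\omega_s)},\qquad \kappa_s(w):=e^{if(w\eta_s)}.
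\]
Then $\rho_s(w)=e^{if(w(2\omega_s-\alpha_s))}=\lambda_s(w)\lambda_s(ws)$. By~\eqref{eq:b}, the new framing is normalised at $c$. By~\eqref{eq:z}, the coordinates at $(w,s)$ are multiplied by $\theta=e^{if(w\alpha_s)}$. Since $w\alpha_s\ne0$, the conditions $\theta\notin E$ only require $f$ to avoid countably many affine hyperplanes.
\end{proof}

\section{Towers}\label{sec:towers}

We now describe the balls around a chamber of a framed building in a form which is suitable for induction.

\begin{definition}\label{def:tower}
Let $n\in\N_0\cup\{\infty\}$. Consider disjoint sets $X_w$ for all $w\in W$ with $\ell(w)\le n$, where $X_1=\{c\}$, and maps $\pi_v\colon X_w\to X_v$ for $v\le w$. Assume that $\pi_w$ is the identity on $X_w$ and that $\pi_u\pi_v=\pi_u$ for $u\le v\le w$.

If $w<ws$, $y\in X_{ws}$ and $x=\pi_w(y)$, we call $y$ an \emph{$s$-successor} of $x$ and $(x,y)$ an \emph{$s$-step}. Assume that each $s$-step has a label $k(x,y)\in K_s\setminus T_s$, whose coordinate we call the \emph{coordinate of the step}. If $w<ws$, $\ell(ws)\le n$ and $x\in X_w$, then $x$ and its $s$-successors form an \emph{$s$-panel}. If $u$ is $J$-reduced and $x\in X_u$, we put
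\[
R_J(x):=\{y\in X_{uv}\mid v\in W_J,\ \ell(uv)\le n,\ \pi_u(y)=x\}.
\]
These data form a \emph{tower of height $n$} if the following conditions hold.
\begin{enumerate}[(T1)]
\item If $w<ws$, $\ell(ws)\le n$ and $x\in X_w$, then the coordinate defines a bijection from the set of $s$-successors of $x$ to $\C$.
\item If $y\in X_w$ and $J\subseteq D(w)$ is an ordinary pair, then the two sequences of steps from $\pi_{ww_J}(y)$ to $y$ have the same product of labels in $K_J$.
\item Let $J=\{s,t\}$ be exceptional with $m_{st}<\infty$, let $u$ be $J$-reduced with $\ell(uw_J)\le n$ and let $x\in X_u$. Then $R_J(x)$ is a generalised $m_{st}$-gon, and $y(st)^{m_{st}}=y$ for all $y\in R_J(x)$.
\end{enumerate}
In (T3), antipodes are defined as~\eqref{eq:antipode} suggests: in each panel, the initial chamber is paired with the successor of coordinate $0$, and the successor of coordinate $z\ne0$ is paired with that of coordinate $-1/\bar z$.
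\end{definition}

\begin{rem}\label{rem:tower}
A framed building with a chamber $c$ yields a tower of infinite height. Here $X_w=\{x\mid\delta(c,x)=w\}$, and $\pi_v(x)$ is the unique chamber in $X_v$ which lies on a minimal gallery from $c$ to $x$.
\end{rem}

\begin{lemma}\label{lem:ordinary}
In a tower of height $n$, let $J$ be ordinary and spherical, let $u$ be $J$-reduced and let $x\in X_u$.
\begin{enumerate}[(i)]
\item For $y\in R_J(x)$, all sequences of steps from $x$ to $y$ have the same product of labels $k(x,y)\in K_J$.
\item The map $y\mapsto k(x,y)T_J$ is a bijection from $R_J(x)$ to the set of chambers of $\Delta_J$ at gallery distance at most $n-\ell(u)$ from $T_J$. It sends $R_J(x)\cap X_{uv}$ onto the chambers at Weyl distance $v$ from $T_J$, and it sends panels onto panels.
\end{enumerate}
\end{lemma}
\begin{proof}
If $y\in X_{uv}$, then the sequences in (i) correspond to the reduced expressions of $v$. These are connected by braid moves, so (i) follows from (T2). In $\Delta_J$, each chamber at Weyl distance $vs>v$ from $T_J$ is $s$-adjacent to a unique chamber at Weyl distance $v$. Thus (ii) follows from (T1) and~\ref{rem:compact}~(v) by induction on $\ell(v)$.
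\end{proof}

\begin{lemma}\label{lem:product}
In a tower of height $n$, let $J$ be the disjoint union of commuting sets $I$ and $I'$, let $u$ be $J$-reduced and let $x\in X_u$. Put $R:=R_J(x)$, and let $v\in W_I$, $v'\in W_{I'}$ with $\ell(uvv')\le n$.
\begin{enumerate}[(i)]
\item If $s\in I$ and $(y,y')$ is an $s$-step with $y\in R\cap X_{uvv'}$, then $(\pi_{uv}(y),\pi_{uvs}(y'))$ is an $s$-step with the same label.
\item The map $(\pi_{uv},\pi_{uv'})\colon R\cap X_{uvv'}\to(R\cap X_{uv})\times(R\cap X_{uv'})$ is bijective.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r\in D(v')$. Since $K_{\{r,s\}}=K_r\times K_s$, condition (T2) at $y'$ shows that the step $(\pi_{uvv'r}(y),\pi_{uvsv'r}(y'))$ has label $k(y,y')$. Thus (i) follows by induction on $\ell(v')$. Assertion (ii) follows from (i) and (T1) by induction on $\ell(v)$.
\end{proof}

\begin{prop}\label{prop:tower}
Every tower of infinite height arises from a framed building as in~\ref{rem:tower}.
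\end{prop}
\begin{proof}
The panels turn $X:=\bigcup_wX_w$ into a connected chamber system whose $J$-residues are the sets $R_J(x)$. Let $J=\{s,t\}$. If $J$ is ordinary, then $R_J(x)\cong\Delta_J$ by~\ref{lem:ordinary}. If $J$ is exceptional and $m_{st}<\infty$, then $R_J(x)$ is a generalised $m_{st}$-gon by (T3). If $m_{st}=\infty$, it is a tree without leaves because the elements of $W_J$ have unique reduced expressions. A gallery from $c$ whose type is a reduced expression of $w$ consists of steps, so it ends in $X_w$. By~\ref{prop:crit}, $X$ is a building, and $X_w=\{x\mid\delta(c,x)=w\}$.

In a panel with initial chamber $x$, put $k(x,x):=1$ and $k(y,y'):=k(x,y)^{-1}k(x,y')$. Then (F1), (F2) and (F3) follow from (T1), \ref{lem:ordinary}~(i) and (T3), respectively.
\end{proof}

\section{The amalgamation theorem}\label{sec:amalg}

\begin{notation}\label{not:Y}
For $i\in\{1,2\}$, let $\Delta_i$ be a framed building with a chamber $c_i$. Let $Y_i\subseteq\Delta_i$ be a countable set which contains $c_i$ and is closed under antipodes and minimal galleries. We regard $\Delta_i$ as a tower based at $c_i$, so that $Y_i$ is closed under the maps $\pi_v$.

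By~\ref{prop:normal}, we may assume that the framing of $\Delta_i$ is normalised at $c_i$. We apply~\ref{prop:rotate} to $\Delta_2$, where $E$ is the set of quotients $z_1/z_2$ of non-zero coordinates $z_i$ of steps in $Y_i$. Neither modification changes the antipodes.

Let $Y=\bigcup_wY_w$ be obtained from the disjoint union of $Y_1$ and $Y_2$ by identifying $c_1w$ with $c_2w$ for all $w\in W$. Here $Y_w$ consists of the chambers at Weyl distance $w$ from $c_1$ or $c_2$. We denote the common apartment by $\Sigma$. The maps $\pi_v$ and the labels of steps are well defined on $Y$, and by the choice of $E$,
\begin{equation}\label{eq:distinct}
\text{distinct $s$-successors in $Y$ of a chamber have distinct coordinates.}
\end{equation}
In the following proposition, we also allow $Y=\emptyset$, in which case no framed buildings need to be given.
\end{notation}

\begin{prop}\label{prop:build}
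There exist a tower $X$ of infinite height and injective maps $\iota\colon Y_w\to X_w$ which commute with the maps $\pi_v$ and preserve the labels of steps.
\end{prop}
\begin{proof}
The case of height $0$ is trivial. Assume that $X$ and $\iota$ have been constructed up to height $n$. We treat each $w\in W$ of length $n+1$ separately. Put $J:=D(w)$ and $u:=ww_J$.

It suffices to construct $X_w$, compatible maps $\pi_v$ on $X_w$ for $v\in uW_J$, and the labels of the new steps. Indeed, any other $v<w$ satisfies $v\le ws$ for some $s\in J$, and $\pi_v:=\pi_v\pi_{ws}$ does not depend on $s$ by~\ref{rem:meet}. The new instances of (T1), (T2) and (T3) take place inside the sets $R_J(x)$ for $x\in X_u$. Further, if $\iota\colon Y_w\to X_w$ commutes with the maps $\pi_{ws}$ and preserves coordinates, then it is injective by induction and~\eqref{eq:distinct}. We distinguish the three cases of~\ref{rem:cases}.

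\medskip\noindent\emph{Case 1: $J$ is reducible.} Write $J$ as the disjoint union of non-empty commuting sets $I$ and $I'$, and put
\[
X_w:=\{(y,y')\in X_{uw_I}\times X_{uw_{I'}}\mid\pi_u(y)=\pi_u(y')\}.
\]
By~\ref{lem:product}~(ii), the enlarged set $R_J(x)$ is identified with $R_I(x)\times R_{I'}(x)$. We define the maps $\pi_v$ componentwise. Each new step changes one component, and we give it the label of the corresponding step in that component. By~\ref{lem:product}~(i), the old steps in $R_J(x)$ obey the same rule. Thus (T1) is inherited from the factors, and so are (T2) and (T3) for pairs contained in $I$ or in $I'$. For a pair which meets both $I$ and $I'$, (T2) holds because the two labels commute.

For $y\in Y_w$, put $\iota(y):=(\iota\pi_{uw_I}(y),\iota\pi_{uw_{I'}}(y))$. For $s\in J$, the chambers $\pi_{ws}\iota(y)$ and $\iota\pi_{ws}(y)$ have the same components, so they are equal. Labels are preserved by~\ref{lem:product}~(i), applied in a building $\Delta_i$ which contains $y$.

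\medskip\noindent\emph{Case 2: $J$ is irreducible and ordinary.} Let $X_w$ be the set of pairs $y=(x,C)$ where $x\in X_u$ and $C\in\Delta_J$ is opposite to $T_J$. By~\ref{lem:ordinary}~(ii), the enlarged set $R_J(x)$ is identified with $\Delta_J$. We define the maps $\pi_v$ by means of the minimal galleries from $T_J$ in $\Delta_J$. Put $y_s:=\pi_{ws}(y)$ for $s\in J$. We claim that the coset $C$ contains an element $g$ with
\begin{equation}\label{eq:g}
g\in k(x,y_s)K_s\qquad\text{for all }s\in J.
\end{equation}

Let $g_0\in C$. As $C$ is $s$-adjacent to $k(x,y_s)T_J$, there is $h_s\in T_J$ with $g_0h_s\in k(x,y_s)K_s$. For distinct $s,t\in J$, both $k(x,y_s)$ and $k(x,y_t)$ lie in $k(x,y_{st})K_{\{s,t\}}$ where $y_{st}:=\pi_{ww_{\{s,t\}}}(y)$. Hence
\[
h_s^{-1}h_t\in K_{\{s,t\}}\cap T_J=T_sT_t.
\]
For each $r\in J$, the $T_r$-component of $h_s$ is therefore the same for all $s\ne r$. Thus there is $h\in T_J$ with $h\in h_sT_s$ for all $s$, and $g:=g_0h$ satisfies~\eqref{eq:g}.

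For any choice of $g$ as in~\eqref{eq:g}, we put $k(y_s,y):=k(x,y_s)^{-1}g$. Its coordinate does not depend on $g$, and (T1) holds by~\ref{rem:compact}~(v). Both products in (T2) equal $k(x,y_{st})^{-1}g$. There is no new instance of (T3).

For $y'\in Y_w$, put $x':=\pi_u(y')$ and $\iota(y'):=(\iota(x'),k(x',y')T_J)$, where $k(x',y')\in K_J$ is computed in a building $\Delta_i$ which contains $y'$. For $s\in J$, the coset $k(x',y')T_J$ is $s$-adjacent to $k(x',\pi_{ws}(y'))T_J$, which corresponds to $\iota\pi_{ws}(y')$ by induction. Hence $\iota$ commutes with $\pi_{ws}$ and preserves coordinates, so it is injective. We may thus choose $g:=k(x',y')$ at the chamber $\iota(y')$. Then $\iota$ preserves labels.

\medskip\noindent\emph{Case 3: $J=\{s,t\}$ is exceptional.} Put $m:=m_{st}$, which is finite, and let $x\in X_u$. Assume first that $x=\iota(x')$ for some $x'\in Y_u$. Let $\Gamma_0$ be the graph whose edges are the chambers $y\in Y_{uv}$ with $v\in W_J$ and $\pi_u(y)=x'$, and whose vertices are their $s$-panels and $t$-panels in $Y$.

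If $x'\notin\Sigma$, then $\Gamma_0$ is a connected subgraph of a residue of $\Delta_1$ or $\Delta_2$. If $x'\in\Sigma$, then it is the union of two such graphs, which intersect in the $2m$-cycle $x'W_J$. By~\ref{lem:glue}, $\Gamma_0$ has girth $2m$ in both cases. By~\ref{lem:action}, the orbits of $W_J$ partition its edges into $2m$-cycles. If $x\notin\iota(Y_u)$, we let $\Gamma_0$ be an unlabelled $2m$-cycle with a distinguished edge $x'$.

Let $\Gamma\supseteq\Gamma_0$ be as in~\ref{lem:complete}. Call two edges at a vertex \emph{partners} if they lie on the same cycle of the partition. Each panel $P$ of $\Gamma$ has a unique chamber $y_P$ nearest to $x'$. If $P$ meets $\Gamma_0$, then $y_P\in\Gamma_0$ because every chamber of $\Gamma_0$ is joined to $x'$ inside $\Gamma_0$ by a gallery of each reduced type that represents its Weyl distance from $x'$.

For each $P$, choose a bijection $z_P\colon P\setminus\{y_P\}\to\C$ with the following properties. It sends the partner of $y_P$ to $0$, it sends the other pairs of partners to pairs $\{z,-1/\bar z\}$, and it agrees with the coordinates given on $\Gamma_0$, if any. This is possible by~\eqref{eq:antipode} and~\eqref{eq:distinct}, because $\Gamma_0$ is countable and closed under partners while $|P|=2^{\aleph_0}$.

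A chamber of $\Gamma$ which is not opposite to $x'$ is joined to $x'$ by a unique minimal gallery. It is determined by the type of this gallery and its sequence of coordinates, and every sequence occurs. By (T1), the same description applies to the part of $R_J(x)$ which has already been constructed. We identify these two sets accordingly. On $\Gamma_0$, this identification agrees with $\iota$.

We now add the chambers of $\Gamma$ opposite to $x'$ to $X_w$, so that $R_J(x)=\Gamma$, and we define the maps $\pi_v$ by the minimal galleries in $\Gamma$. A new step $(y_P,y)$ receives its label from $Y$ if it has one, and otherwise any label of coordinate $z_P(y)$. The inclusion $\Gamma_0\subseteq\Gamma$ extends $\iota$. Condition (T1) holds by construction. The antipodes in $\Gamma$ are the partners, so (T3) holds. There is no new instance of (T2). This completes the induction.
\end{proof}

\begin{theorem}\label{thm:amalg}
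\leavevmode
\begin{enumerate}[(i)]
\item There exists a framed building of type $(W,S)$.
\item For $i\in\{1,2\}$, let $A_i$ be a finite set of chambers in a framed building $\Delta_i$ and let $c_i\in A_i$. Then there exist a framed building $\Delta$ and $W$-equivariant isometric embeddings $\iota_i\colon A_iW\to\Delta$ with $\iota_1(c_1)=\iota_2(c_2)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Assertion (i) follows from~\ref{prop:build} with $Y=\emptyset$ and~\ref{prop:tower}.

For (ii), let $Y_i$ be the closure of $A_i$ under antipodes and minimal galleries. It is countable because two chambers are joined by finitely many minimal galleries. By~\ref{prop:build} and~\ref{prop:tower}, we obtain a framed building $\Delta$ and injective maps $\iota_i\colon Y_i\to\Delta$ which send $c_i$ to $c$. If a panel of $\Delta_i$ meets $Y_i$, then its chamber nearest to $c_i$ lies in $Y_i$. Hence $\iota_i$ preserves $s$-adjacency and, by~\eqref{eq:antipode}, antipodes. Any two chambers of $Y_i$ are joined inside $Y_i$ by a gallery of reduced type, and its image is a gallery of the same type. Thus $\iota_i$ preserves Weyl distances.
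\end{proof}

\section{Chamber-transitive buildings}\label{sec:main}

It remains to pass from amalgams to automorphisms. For the basic model theory in this section, see \cite{Hod}.

\begin{notation}
We regard framed buildings as structures for the countable language with a binary relation $\delta_w$ for each $w\in W$ and a unary function $x\mapsto xs$ for each $s\in S$. The labels are not part of the language. We denote by $\mathcal T$ the set of all $\forall\exists$-sentences which hold in every framed building of type $(W,S)$. It is consistent by~\ref{thm:amalg}~(i), and its class of models is closed under unions of chains. For a finite tuple $\mathbf a$ in a structure $M$, we write $\etp_M(\mathbf a)$ for the set of existential formulas that $\mathbf a$ satisfies in $M$.
\end{notation}

\begin{lemma}\label{lem:models}
Let $M$ be a model of $\mathcal T$. The relation ``$\delta_w(x,y)$ for some $w$'' is an equivalence relation on $M$. Each class is a thick building of type $(W,S)$ with a right action of $W$ such that $\delta(x,xw)=w$.
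\end{lemma}
\begin{proof}
The theory $\mathcal T$ says that the relations $\delta_w$ are pairwise disjoint, that $\delta_1$ is equality and that $\delta_w(x,y)$ implies $\delta_{w^{-1}}(y,x)$. For any $v,w$, it also says that $\delta_v(x,y)$ and $\delta_w(y,y')$ imply $\delta_u(x,y')$ for one of the finitely many $u$ with $\ell(u)\le\ell(v)+\ell(w)$. This proves the first assertion. The remaining axioms of a Weyl distance, thickness and the assertions of~\ref{lem:action} are families of $\forall\exists$-sentences.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $M$ be a model of $\mathcal T$ and let $a,a'\in M$. Then there is a model $N\supseteq M$ of $\mathcal T$ with $\etp_M(a')\subseteq\etp_N(a)$.
\end{lemma}
\begin{proof}
By the compactness theorem, applied to the diagram of $M$, it suffices to show that any two formulas $\phi_1\in\etp_M(a)$ and $\phi_2\in\etp_M(a')$ are satisfied by one element in some model of $\mathcal T$. The universal sentence $\forall x\,\neg\phi_i(x)$ is false in $M$, so it fails in some framed building $\Delta_i$. Let $c_i\in\Delta_i$ satisfy $\phi_i$, and let $A_i$ consist of $c_i$ and witnesses for $\phi_i(c_i)$. The maps $\iota_i$ in~\ref{thm:amalg}~(ii) are embeddings of structures, so $\iota_1(c_1)=\iota_2(c_2)$ satisfies both formulas.
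\end{proof}

\begin{prop}\label{prop:trans}
There is a countable model of $\mathcal T$ with a transitive automorphism group.
\end{prop}
\begin{proof}
There is a model $M$ of $\mathcal T$ which is existentially universal in the following sense: if $\mathbf a$ is a finite tuple in $M$ and $b$ is an element of a model $N\supseteq M$ of $\mathcal T$, then $\etp_N(\mathbf a,b)\subseteq\etp_M(\mathbf a,b')$ for some $b'\in M$. To obtain it, start with any model. Run transfinitely through all sets of existential formulas in one variable over finite tuples, and pass to an extension which realises the set whenever there is one among the models of $\mathcal T$. Take unions at limit stages, and repeat the whole process countably many times.

We write $\etp$ for $\etp_M$. Note that $\etp_N(\mathbf a)=\etp(\mathbf a)$ for all models $N\supseteq M$ of $\mathcal T$. By~\ref{lem:compact}, it follows that
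\begin{equation}\label{eq:types}
\etp(a)=\etp(a')\qquad\text{for all }a,a'\in M.
\end{equation}

Now let $\mathbf a,\mathbf a'$ be finite tuples with $\etp(\mathbf a)\subseteq\etp(\mathbf a')$. Any finite part of the diagram of $M$ can be satisfied in $M$ with $\mathbf a'$ in place of $\mathbf a$. By compactness, there is a model $N\supseteq M$ of $\mathcal T$ with $\etp(\mathbf a')\subseteq\etp_N(\mathbf a)$. Thus $\etp(\mathbf a)=\etp(\mathbf a')$.

Further, let $b\in M$. The set of formulas $\phi(\mathbf a',y)$ with $\phi\in\etp(\mathbf a,b)$ is finitely satisfiable in $M$. Hence it is realised in an elementary extension of $M$, and therefore by some $b'\in M$. By the previous paragraph, $\etp(\mathbf a,b)=\etp(\mathbf a',b')$.

We have shown that the maps $\mathbf a\mapsto\mathbf a'$ with $\etp(\mathbf a)=\etp(\mathbf a')$ form a back-and-forth system. Thus they preserve all first-order formulas. By~\eqref{eq:types}, each formula in one variable holds for all elements of $M$ or for none. In other words, the complete theory of $M$ has only one $1$-type. Like every complete theory in a countable language, it has a countable homogeneous model, and in such a model any two elements of the same type are conjugate under an automorphism.
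\end{proof}

We drop the standing assumption of~\ref{not:cox} to formulate the main result.

\begin{theorem}\label{thm:main}
For a Coxeter system $(W,S)$ of finite rank, the following are equivalent:
\begin{enumerate}[(a)]
\item The diagram of $(W,S)$ has no subdiagram of type $H_3$.
\item There is a thick building of type $(W,S)$ with a chamber-transitive automorphism group.
\item There are a countable thick building $\Delta$ of type $(W,S)$, a partition of $\Delta$ into apartments and a chamber-transitive group of automorphisms of $\Delta$ which preserves this partition.
\end{enumerate}
\end{theorem}
\begin{proof}
Clearly (c) implies (b). Since there is no thick building of type $H_3$ by \cite{T77}, (b) implies (a).

Assume (a). Let $M$ be the model from~\ref{prop:trans} and let $\Delta\subseteq M$ be one of the classes in~\ref{lem:models}. Then $\Delta$ is a countable thick building of type $(W,S)$, and it is partitioned into the apartments $xW$. An automorphism of $M$ which maps a chamber of $\Delta$ into $\Delta$ stabilises $\Delta$, and it preserves the Weyl distance and the partition. Hence the stabiliser of $\Delta$ in the automorphism group of $M$ has the properties required in~(c).
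\end{proof}

\begin{rem}
Conditions (a) and (b) are also equivalent in infinite rank. Assume (a). For each finite $J\subseteq S$, choose a thick building $B_J$ of type $(W_J,J)$ with a chamber-transitive group $G_J$, and let $\delta_w$ be the empty relation on $B_J$ for $w\notin W_J$. Take an ultrafilter on the set of all such $J$ which contains $\{J\mid J\supseteq J_0\}$ for every finite $J_0$. The ultraproduct of the groups $G_J$ acts transitively on the ultraproduct of the structures $B_J$. The latter is a disjoint union of thick buildings of type $(W,S)$ by the proof of~\ref{lem:models}, where $u$ can be restricted to products of the generators occurring in $v$ and $w$. Any one of these buildings satisfies~(b).
\end{rem}

\end{document}
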